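# An Almost-Linear-Time PTAS for Packing and Covering over Flow Polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an approximation algorithm for minimum-cost flow with arbitrary packing and covering side constraints. Let $n$ be the number of edges plus the number of non-zeros in the side constraints. The algorithm deterministically computes a flow that meets all demands and capacities exactly, meets each side constraint within a factor of $1\pm\varepsilon$, and costs at most $\mathrm{opt}+1/\mathrm{poly}(n)$. It takes time $n^{1+o(1)}/\varepsilon$, regardless of the number and width of the side constraints. For side constraints with coefficients of both signs, a simpler algorithm achieves relative error $\varepsilon$ in each coefficient in time $n^{1+o(1)}/\varepsilon^2$.

## 1 Introduction

A *mixed packing and covering* problem over a polytope $P$ in the non-negative orthant is a linear program
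$$\min\{c\cdot x:\ Mx\le b,\ \ M'x\ge b',\ \ x\in P\},\tag{1}$$
where $M,M'$ are non-negative and $b,b'$ are positive. When $P$ is the whole orthant the problem is *explicit*. Koufogiannakis and Young [15] gave a nearly linear-time approximation scheme for explicit packing and covering. The question they singled out at the end of their paper is what can be done for non-trivial $P$, with flows as the test case.

This paper treats every *flow polytope*: $P$ is the set of flows $0\le x\le u$ in a directed graph that meet given supplies and demands at the vertices. Then (1) is minimum-cost flow with side constraints. It includes multicommodity flow, flows and assignments under many budgets or quotas, and linear programs whose exponentially many columns are the paths of an acyclic graph.

Let $n$ be the number of edges plus the number of non-zeros in the side constraints, and let $\delta$ be any inverse polynomial in $n$. The main result (Theorem 4) is a deterministic algorithm that, for any feasible instance with polynomially bounded integer data, finds
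$$x\in P\quad\text{with}\quad Mx\le(1+\varepsilon)b,\qquad M'x\ge(1-\varepsilon)b',\qquad c\cdot x\le \mathrm{opt}+\delta$$
in time $n^{1+o(1)}/\varepsilon$. Up to the $n^{o(1)}$ factor, this is a common generalization of the almost-linear bound for minimum-cost flow [8] and the $\tilde O(n/\varepsilon)$ bounds for explicit packing and covering [1, 22].

A second result (Theorem 2) allows *any* side constraints $Ax\le b$. In time $n^{1+o(1)}/\varepsilon^2$ it finds $x\in P$ with the same cost guarantee and with $Ax\le b+\varepsilon|A|x+\delta$, where $|A|$ is the entrywise absolute value. This is componentwise backward error in the sense of Oettli and Prager [19]. Thus every linear program with polynomially bounded data and variables can be solved to such error in almost-linear time, with a given network subsystem enforced exactly.

Exact conservation matters here. If it were treated as one more approximate constraint, the errors would compound to $(1\pm\varepsilon)^h$ along a path with $h$ edges.

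### 1.1 Related work

The classical approach to (1) is Lagrangian relaxation, which prices the side constraints and repeatedly optimizes over $P$. The number of oracle calls grows with the width of the instance [20], or with the number of side constraints [14, 23]. Kolmogorov [16] recently analyzed mixed constraints over products of polytopes, again with a width-dependent bound. Each of these methods makes polynomially many oracle calls in the worst case, even for constant $\varepsilon$. So an almost-linear-time flow oracle does not make them almost linear.

Faster algorithms exploit special structure. Chekuri and Quanrud [5] give nearly linear-time schemes for several implicit packing problems. Madry [17] accelerates multicommodity flow with dynamic shortest paths. The closest work is by Chen, Graur and Sidford [6], who solve directed $k$-commodity flow on $m$ edges in time $m^{1+o(1)}k/\varepsilon$, extending Sherman's bound for undirected graphs [21]. Their algorithm optimizes over one commodity at a time, and each shared constraint contains just one variable from each commodity. In (1), a constraint may involve any edges of a single network. We know of no earlier almost-linear-time algorithm for that case, even for constant $\varepsilon$.

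Our technical starting point is the $\ell_1$ interior-point method of Chen et al. [8], whose power barrier we use. We call the dynamic minimum-ratio-cycle data structure of [7] as a black box. Cycle steps were combined with multiplicative weights, for undirected flows, in [4].

*Dependence on $\varepsilon$.* For explicit problems, the rate $1/\varepsilon$ is known for pure packing and covering [1, 22]; see [12] for their oracle complexity. For explicit mixed problems, Young [24] gives time $\tilde O(n/\varepsilon^2)$, and Boob, Sawlani and Wang [2] obtain the rate $1/\varepsilon$ with a width factor. Our outer loop is Nesterov's dual extrapolation [18], analyzed in the manner of [21, 11]. The form of its regularizer is due to Sherman [21], and entropic versions appear in [2, 6]. The idea of confining the iterates to a region of low congestion comes from [6].

*Comparison to exact methods.* The dependence on $\varepsilon$ cannot be made polylogarithmic without solving general linear programs to high accuracy in almost-linear time. This holds already for two-commodity flow [13].

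### 1.2 Technical roadmap

We do not solve a sequence of flow problems at fixed prices. The prices of the side constraints change *inside* one flow computation, which moves the flow one cycle at a time.

*Charging side constraints to edge lengths.* The data structure finds good circulations $\Delta$ when the size of a step is measured by a weighted norm $\sum_jL_j|\Delta_j|$. A side constraint with slack $s_i$ would measure the step by $|A_i\Delta|/s_i$, which is not of this form. We use the larger quantity $|A_i||\Delta|/s_i$, ignoring cancellation. The loss is small for two reasons. First, flows are non-negative, so $|A_i||x^*-x|\le|A_i|x^*+|A_i|x$ for an optimal flow $x^*$. Second, after relaxing the constraint by $\varepsilon|A_i|x$, a new non-convex barrier keeps $s_i$ from falling much below that amount.

*Slowly changing estimates.* A change to one edge changes the gradient on all edges that share its constraint. We weight each constraint by its number of non-zeros. Its price then needs refreshing only after that many edge changes, which pay for the refresh. These two ideas give the slow algorithm.

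*Acceleration.* The full algorithm reduces (1) to $\tilde O(1/\varepsilon)$ regularized problems. These are not separable, and they must be solved to high accuracy. We show that the curvature of the regularizer pays for the ignored cancellation, so cycle steps solve each of them in almost-linear time.

Section 2 presents the slow algorithm. Section 3 gives the full algorithm and its approximation guarantee, and Section 4 bounds its running time. Section 5 gives applications.

### 1.3 Preliminaries

Write poly for $n^{O(1)}$, and assume $n$ is large. The input numbers are integers of magnitude at most poly, and $1/\mathrm{poly}\le\varepsilon,\delta\le1/2$. We set $\mathrm{opt}=\infty$ for infeasible instances. As in [7, 8], numbers are stored to polylogarithmically many bits. The analysis tolerates inverse-polynomial errors in all computed gradients, lengths and minima. A *circulation* is a signed edge vector with zero net flow at every vertex. For edge vectors $\ell$ and $\Delta$, let $\|\ell\Delta\|=\sum_j\ell_j|\Delta_j|$.

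*Normal form.* Write the side constraints as $Ax\le b$. By Lemma 8 in the appendix, after increasing $n$ by a constant factor, we may assume there are at most $n$ edges and that the following hold.

- **(N1)** The rows of $A$ have disjoint non-empty supports $B_i$, called *blocks*. Let $n_i=|B_i|$, and let $a_j=|A_{ij}|$ for $j\in B_i$. Every other edge is a block by itself and has $a_j=0$.
- **(N2)** We know a flow $x^0\in P$ with $\min(x^0_j,u_j-x^0_j)\ge1/\mathrm{poly}$ for all $j$.
- **(N3)** For a feasible instance of (1), some optimal $x^*$ has $|A|x^*\le\mathbf 1$, and it suffices to achieve $Ax\le b+\varepsilon\mathbf 1$.

*The data structure.* The following restates the fully dynamic minimum-ratio-cycle solver of [7] in our notation.

**Theorem 1** (Chen, Kyng, Liu, Meierhans and Probst Gutenberg). *For some $\gamma=n^{o(1)}$ there is a deterministic data structure for graphs with at most $n$ edges with the following behavior. It is initialized with a flow $x$, costs $c$, gradients $g$, lengths $\ell>0$, and parameters $\kappa',\beta\in(0,1)$. It can return $x_j$ or $c\cdot x$, and it can update $(g_j,\ell_j)$. It also supports an operation* step, *which does one of two things.*

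- *It certifies that $g\cdot\Delta\ge-\kappa'\|\ell\Delta\|$ for every circulation $\Delta$.*
- *It adds to $x$ a circulation with $\|\ell\Delta\|\le\beta$ and $g\cdot\Delta\le-\kappa'\beta/\gamma$. It then reports a set of edges that includes every $j$ whose flow has moved by more than $\beta/\ell_j$ since $j$ was last reported or updated.*

*Any $T$ operations report at most $\gamma T$ edges and, with initialization, take time $(n+T)n^{o(1)}$. This assumes that the data, and the reciprocals of the lengths and parameters, are at most $\exp(\log^{O(1)}n)$.*

*The capacity barrier.* Let $\alpha=1/\ln n$, and let $S=\mathrm{poly}$ exceed every slack that occurs below. Define $\sigma(s)=(S/s)^\alpha\ge1$. Note that $\sigma(s)=O(1)$ for $s\ge1/\mathrm{poly}$. Edge $j$ has two *capacity slacks*, $x_j$ and $u_j-x_j$. Define
$$\Psi_0(x)=\sum_s\frac{\sigma(s)}\alpha,\qquad L^0_j(x)=\frac{\sigma(x_j)}{x_j}+\frac{\sigma(u_j-x_j)}{u_j-x_j},$$
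where $\sum_s$ ranges over all capacity slacks. If $x^*\in P$ has capacity slacks $s^*$ and $\Delta=x^*-x$, then
$$\nabla\Psi_0(x)\cdot\Delta=\sum_s\sigma(s)\Big(1-\frac{s^*}s\Big),\qquad\|L^0\Delta\|\le\sum_s\sigma(s)\Big(1+\frac{s^*}s\Big).\tag{2}$$

## 2 Slow algorithm (cycle steps)

In this section the entries of $A$ have arbitrary signs. We first give two subroutines, which the full algorithm also uses.

*Descent with estimates.* Let $\Phi$ be a sum of continuously differentiable functions of single blocks. Its domain is a product of open sets, one per block. Let each *length* $L_j(x)>0$ depend only on the block of $j$.

Call $(\Phi,L)$ *stable* if the following holds for some constant $C\ge1$. Suppose $x$ is in the domain, $x'$ differs from $x$ only on one edge $k$ of a block $B$, and $\theta=L_k(x)|x'_k-x_k|\le1/C$. Then $x'$ is in the domain, and for every $j\in B$,
$$|\partial_j\Phi(x')-\partial_j\Phi(x)|+|L_j(x')-L_j(x)|\ \le\ C\theta L_j(x)\cdot\begin{cases}1&j=k,\\ 1/|B|&j\ne k.\end{cases}\tag{3}$$
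We call such a change a *move of size $\theta$*.

In both of our uses, $\partial_j\Phi$ and $L_j$ are explicit functions of $x_j$ and of at most two sums over the block, with one term per edge. By maintaining these sums we can evaluate them in polylogarithmic time.

For $0<\kappa\le1$, call $x$ *$\kappa$-stationary* if $\nabla\Phi(x)\cdot\Delta+\kappa\|L(x)\Delta\|\ge0$ for every circulation $\Delta$.

> **descend**$(\Phi,L,x,\kappa)$
> 1. Let $\beta=\kappa/(200C\gamma)$ and $\bar x=x$. Initialize the data structure with $g=\nabla\Phi(x)$, $\ell=L(x)$, $\kappa'=\kappa/4$ and $\beta$.
> 2. Call *step*. If it gives a certificate, return $x$.
> 3. Mark the reported edges. If a block $B$ has had at least $|B|$ reports since it was last refreshed, *refresh* it by marking all its edges.
> 4. Set $\bar x_j=x_j$ for all marked $j$. Then, for each marked $j$, update $g_j=\partial_j\Phi(\bar x)$ and $\ell_j=L_j(\bar x)$.
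> 5. Clear the marks and go to line 2.

The first lemma shows that the stored gradients and lengths, although out of date, are accurate enough.

**Lemma 1.** *Suppose $(\Phi,L)$ is stable. Each step of* descend *stays in the domain and decreases $\Phi$ by $\Omega(\kappa^2/\gamma^2)$. The returned flow is $\kappa$-stationary. The first $T$ steps take time $(n+T)n^{o(1)}$, provided $L$ and $\nabla\Phi$ at the iterates lie in the range allowed by Theorem 1.*

*Proof.* At the start of a step, call $\hat x$ *near* if $\ell_k|\hat x_k-\bar x_k|\le2\beta$ for all $k$. The reporting guarantee gives $\ell_k|x_k-\bar x_k|\le\beta$, so the whole segment traversed by the step is near. We claim that every near $\hat x$ is in the domain and satisfies
$$|\partial_j\Phi(\hat x)-g_j|+|L_j(\hat x)-\ell_j|\le24C\beta\,\ell_j\le\frac{\kappa}{8\gamma}\,\ell_j\qquad\text{for all }j.\tag{4}$$

Use induction on the step and, within a step, on the number of coordinates in which $\hat x$ differs from $\bar x$. Fix an edge $j$, with block $B$. When $j$ was last updated, $g_j$ and $\ell_j$ were exact at $\bar x$. Since then, $\bar x$ has changed on $B$ by fewer than $|B|$ single-edge moves, none on $j$. At most $|B|$ further moves, at most one of them on $j$, lead to $\hat x$.

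Each of these moves changes some edge $k$ by at most $2\beta/\ell_k$, for the value of $\ell_k$ at that time. It starts at a point that was then near and is covered by the induction hypothesis, so $L_k\le2\ell_k$ there. Hence each move has size at most $4\beta$, and the factors multiplying $L_j$ in (3) sum to at most $12C\beta$. It follows that $L_j\le e^{12C\beta}\ell_j\le2\ell_j$ throughout. Summing (3) over the moves gives (4).

By (4) and the mean value theorem, a step changes $\Phi$ by at most
$$-\frac{\kappa\beta}{4\gamma}+\frac{\kappa\beta}{8\gamma}=-\frac{\kappa\beta}{8\gamma}.$$
At termination, (4) gives $\nabla\Phi(x)\cdot\Delta\ge-\frac38\kappa\|\ell\Delta\|\ge-\kappa\|L(x)\Delta\|$ for every circulation $\Delta$. Finally, the number of updates is at most twice the number of reports, so Theorem 1 gives the time bound. ∎

*Following the central path.* Let $H$ be an objective, $F$ a target value, and $\Psi\ge\Psi_0$ a barrier. Define
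$$\Phi_\mu=(H-F)/\mu+\Psi .$$

> **follow**$(H,\Psi,L,x,\kappa)$, where initially $\Psi(x)=O(n\log n)$
> 1. Choose $\mu=\mathrm{poly}$ with $\mu\ge H(x)-F$.
> 2. For $O(\log n)$ phases: set $x=$ **descend**$(\Phi_\mu,L,x,\kappa)$, then halve $\mu$.

The lengths may depend on $\mu$. The constant $F$ does not affect the steps. Call a phase *good* if it ends at a flow with
$$(H(x)-F)/\mu\le3\alpha\Psi(x).\tag{5}$$

**Lemma 2.** *Suppose each $(\Phi_\mu,L)$ is stable. As long as $H\ge F$ and all completed phases are good, $\Psi\le\Phi_\mu=O(n\log n)$ and the number of steps is at most $n^{1+o(1)}/\kappa^2$. If this lasts to the end, the final flow has $H(x)\le F+\delta$, for any prescribed $\delta\ge1/\mathrm{poly}$.*

*Proof.* Initially $\Phi_\mu=O(n\log n)$. Steps decrease $\Phi_\mu$. By (5), halving $\mu$ multiplies it by at most $1+3\alpha$, and there are $O(1/\alpha)$ phases. This proves the bound on $\Phi_\mu$. Since $\Phi_\mu\ge0$, Lemma 1 bounds the number of steps. Finally, $H-F\le\mu\Phi_\mu$, and the right side shrinks by a factor of $(1+3\alpha)/2$ or better in each phase. ∎

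*The barrier for side constraints.* For each row $i$ define a tolerance, a relaxed slack, and their ratio:
$$t_i=\varepsilon|A_i|x+\delta,\qquad s_i=b_i-A_ix+t_i,\qquad q_i=t_i/s_i .$$
On the domain where all capacity slacks and all $s_i$ are positive, let
$$\phi_i=\frac{\sigma(s_i)}\alpha+e^{q_i-1},\qquad\Psi=\Psi_0+\sum_in_i\phi_i .$$
The term $e^{q_i-1}$ need not be convex in $x$. Its purpose is to keep $q_i=O(\log n)$. Define weights and lengths by
$$w_i=\sigma(s_i)+q_ie^{q_i-1},\qquad L_j=L^0_j+\frac{n_iw_ia_j}{s_i}\quad(j\in B_i),$$
with $L_j=L_j^0$ for edges in no row. Differentiating gives
$$\nabla\phi_i=\frac{-w_i\nabla s_i+e^{q_i-1}\nabla t_i}{s_i}.\tag{6}$$
Since $\sigma\ge1$ and $(2-q)e^{q-1}\le1$ for all $q$,
$$w_i\ge\max(1,q_i),\qquad w_i\ge2e^{q_i-1}.\tag{7}$$

**Lemma 3.** *With $H(x)=c\cdot x$, the pair $(\Phi_\mu,L)$ is stable.*

*Proof.* The objective has constant gradient. A move of size $\theta$ on edge $k$ changes each capacity slack of $k$ by a factor of $1\pm\theta$. So it changes $\partial_k\Psi_0$ and $L_k^0$ by $O(\theta)L_k^0$.

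If $k\in B_i$, the move changes $s_i$ and $t_i$ by at most $2\theta s_i/(n_iw_i)$ each. Hence $q_i$ changes by $O(\theta(1+q_i)/(n_iw_i))$, which is $O(\theta/n_i)$ by (7). Using (7) again, each of $s_i$, $e^{q_i-1}$ and $w_i$ changes by a factor of $1\pm O(\theta/n_i)$. We have $|\partial_js_i|\le2a_j$ and $|\partial_jt_i|\le a_j$. So by (6), both $n_i\partial_j\phi_i$ and $n_iw_ia_j/s_i$ change by $O(\theta/n_i)L_j$. ∎

The next lemma is the heart of the slow algorithm. At a stationary flow, the direction toward an exactly feasible flow cannot improve the cost by much.

**Lemma 4.** *Let $\kappa=\alpha^3\varepsilon/9$. Suppose $x$ is $\kappa$-stationary for $\Phi_\mu$ and $\Psi(x)\le n^2$. Then every $x^*\in P$ with $Ax^*\le b$ satisfies $(c\cdot x-c\cdot x^*)/\mu\le3\alpha\Psi(x)$.*

*Proof.* Let $\Delta=x^*-x$, and let stars denote values at $x^*$. Feasibility gives $t_i^*\le s_i^*$. By (6) and (7),
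$$\nabla\phi_i\cdot\Delta=\sigma(s_i)-w_i\frac{s_i^*}{s_i}+e^{q_i-1}\frac{t_i^*}{s_i}\ \le\ \sigma(s_i)-\frac{w_i}2\cdot\frac{s_i^*}{s_i}.$$
Because $x,x^*\ge0$, we have $\sum_{j\in B_i}a_j|\Delta_j|\le(t_i^*+t_i)/\varepsilon$. Therefore
$$\sum_{j\in B_i}\frac{w_ia_j}{s_i}|\Delta_j|\ \le\ \frac{w_i}\varepsilon\Big(\frac{s_i^*}{s_i}+q_i\Big).$$
Substitute these bounds and (2) into the definition of stationarity. Since $\kappa\le\varepsilon/2$, each ratio $s^*/s$ has a non-positive total coefficient and can be dropped. This leaves
$$\frac{c\cdot x-c\cdot x^*}\mu\ \le\ 2\sum_s\sigma(s)+\sum_in_i\sigma(s_i)+\frac\kappa\varepsilon\sum_in_iw_iq_i .$$
The first two terms total at most $2\alpha\Psi$. From $e^{q_i-1}\le\Psi\le n^2$ we get $q_i\le3/\alpha$, and then $w_i\le(3/\alpha)\phi_i$. So the last term is at most $\alpha\Psi$. ∎

**Theorem 2.** *Let $P$ be a flow polytope and let $A$ have arbitrary signs. In time $n^{1+o(1)}/\varepsilon^2$, a deterministic algorithm either correctly reports that $\min\{c\cdot x:Ax\le b,\ x\in P\}$ is infeasible, or returns $x\in P$ with*
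$$Ax\le b+\varepsilon|A|x+\delta\mathbf 1\qquad\text{and}\qquad c\cdot x\le\mathrm{opt}+\delta .$$

*Proof.* Let the integer $Z=\mathrm{poly}$ bound $|c\cdot x|$ and all $|A_ix-b_i|$ on $P$. Give each row an artificial variable with coefficient $-1$ and cost $\lceil3Z/\delta\rceil$. Realize it as an edge of a new isolated cycle with capacity $2Z$ and initial flow $Z$. Together with $x^0$, this gives a flow with $s_i\ge t_i\ge\delta$ for all $i$, so $\Psi=O(n\log n)$.

Given a guess $F\in[-Z,Z]$, run **follow** with $\kappa=\alpha^3\varepsilon/9$. Stop with success as soon as $c\cdot x\le F$. Stop with failure if a phase is not good. If neither happens, succeed at the end.

By Lemmas 2 and 3, $\Psi=O(n\log n)$ while the run continues. So all slacks are at least $\exp(-O(\log^2n))$ and all $w_i$ are at most poly. The range condition of Theorem 1 therefore holds, and the run takes time $n^{1+o(1)}/\varepsilon^2$.

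If $F\ge\mathrm{opt}$, apply Lemma 4 to an optimal flow with the artificial variables set to zero. It shows that every phase is good, so the run succeeds.

A successful run ends with cost at most $F+\delta$. Each artificial variable is then at most $\delta$. Since $s_i>0$, dropping these variables leaves $Ax\le b+\varepsilon|A|x+3\delta\mathbf 1$ and does not increase the cost.

Failure at $F=Z$ proves infeasibility. Otherwise, bisection finds a successful guess $F\le\mathrm{opt}+\delta$ in $O(\log n)$ runs. Dividing $\delta$ by 3 finishes the proof. ∎

## 3 Full algorithm

We now turn to problem (1). Assume it is feasible, and fix $x^*$ as in (N3). Also fix a polynomially bounded cost budget $F\ge\mathrm{opt}+\delta$. Section 4 finds $F$ by bisection.

The algorithm works with pairs $v=(x,y)$ of a flow and a vector of row prices, in the set
$$\mathcal V=\{(x,y):\ x\in P,\ \ c\cdot x\le F,\ \ \mathbf 0\le y\le\mathbf 1\}.$$
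Let $G(x,y)=(A^{\mathsf T}y,\ b-Ax)$.

*The regularizer.* Let $\lambda=3\ln(n+1)$ and $K=8\lambda^3$. For $j\in B_i$ define
$$z_j=a_jx_j+\frac1n,\qquad h_j=1+\ln(nz_j),\qquad\rho_i(x)=\sum_{j\in B_i}z_j\ln(nz_j).$$
Then $\rho_i$ is convex and $\partial_j\rho_i=a_jh_j$. From $z\ln(nz)\ge z-1/n$ we get
$$|A_i|x\le\rho_i,\qquad\sum_{j\in B_i}z_j\le1+\rho_i,\qquad1\le h_j\le1+\ln(n(1+\rho_i))\le\max(\lambda,\rho_i).\tag{8}$$
By (N3), $\rho_i(x^*)\le2\ln(n+1)$. The regularizer is
$$R(x,y)=\sum_i\Big(y_i\rho_i(x)+Ky_i\ln(ny_i)+e^{\rho_i(x)-\lambda}\Big).$$
The last term is a *wall*. It is negligible at $x^*$, and it prevents heavy loads even on rows whose price is tiny. From now on, the weight of row $i$ is
$$w_i=y_i+e^{\rho_i-\lambda}.$$

For a vector $\xi$, let $f_\xi(v)=\xi\cdot v+R(v)$ and $V(\xi)=\min_{\mathcal V}f_\xi$. All vectors $\xi$ below are polynomially bounded. So the terms of $f_\xi$ other than the walls total at least $-\mathrm{poly}$, and $V(\xi)\le f_\xi(x^*,\mathbf 0)\le\mathrm{poly}$.

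It follows that whenever $f_\xi(v)\le\mathrm{poly}$, all $\rho_i$ are $O(\log n)$. Let $\Lambda=O(\log n)$, with $\Lambda\ge\lambda$, be this bound for the polynomials that occur here and in Section 4. Those polynomials do not depend on $\Lambda$. Call a point *tame* if all $\rho_i\le\Lambda$. In particular, approximate minimizers of $f_\xi$ are tame.

Set
$$\chi=\frac1{640\Lambda^5},\qquad\eta=\frac\chi{4\Lambda},\qquad T=\Big\lceil\frac{2K\lambda}{\eta\varepsilon}\Big\rceil,\qquad\delta_1=\frac{\eta\varepsilon}6 .$$
The subroutine **prox**$(\xi)$ returns $v\in\mathcal V$ with $f_\xi(v)\le V(\xi)+\delta_1$. It is implemented in Section 4.

> **solve**
> 1. Set $\xi=0$.
> 2. For $t=1,\dots,T$: let $\hat v=$ **prox**$(\xi)$, let $v_t=$ **prox**$(\xi+\eta G(\hat v))$, and add $\eta G(v_t)$ to $\xi$.
> 3. Return the average of the flows in $v_1,\dots,v_T$.

*Approximation guarantee.* We measure the curvature of $R$ by
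$$J(v,v')=R(v)+R(v')-2R\big(\tfrac{v+v'}2\big).$$
For $v=(x,y)$ and $v'=(x',y')$, let $d_j=a_j|x'_j-x_j|$ and
$$D_i=\sum_{j\in B_i}d_j,\qquad E_i=\sum_{j\in B_i}\frac{d_j^2}{z_j+d_j},\qquad Y_i=\frac{(y'_i-y_i)^2}{y_i+|y'_i-y_i|},$$
with $0/0=0$. Here $z_j$ and $w_i$ are evaluated at $v$. The next lemma is used both for the guarantee and for the running time.

**Lemma 5.** *$R$ is convex for $x\ge\mathbf 0$ and $\mathbf 0\le y\le\mathbf 1$. If $v$ and $v'$ are tame, then $D_i\le2\Lambda$ and*
$$J(v,v')\ \ge\ \chi\sum_i\big(w_i(E_i+D_i^2)+Y_i\big).$$

*Proof.* By continuity we may assume all prices are positive. Fix a row, drop its index, and let dots denote derivatives along the segment from $v$ to $v'$. Write $W=e^{\rho-\lambda}$. At any point of the segment, $\ddot\rho=\sum_jd_j^2/z_j$, and the row contributes
$$\ddot R=(y+W)\ddot\rho+W\dot\rho^2+2\dot y\dot\rho+K\dot y^2/y .$$
The cross term satisfies $2|\dot y\dot\rho|\le K\dot y^2/(2y)+2y\dot\rho^2/K$. We absorb the last term in one of two ways.

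- If $\rho\ge\lambda$, then $W\ge1\ge y$, so $2y\dot\rho^2/K\le W\dot\rho^2$.
- If $\rho\le\lambda$, then Cauchy–Schwarz and (8) give $\dot\rho^2\le(\sum_jh_j^2z_j)\ddot\rho\le2\lambda^3\ddot\rho$. So $2y\dot\rho^2/K\le y\ddot\rho/2$.

In both cases
$$\ddot R\ \ge\ \tfrac12(y+W)\ddot\rho+K\dot y^2/(2y),\tag{9}$$
which proves convexity.

Now let $v$ and $v'$ be tame. By (8), $D\le2\Lambda$, and $|\dot\rho|\le2\Lambda^2$ at $v$. Parametrize the segment by $\tau\in[0,1]$, and consider $\tau\le\tau_0=1/(4\Lambda^2)$. There, by convexity, $\rho$ has dropped by at most $1/2$. So $y+W$ is at least half of its initial value $w$. Also, $z_j$ has grown by at most $d_j$, and $y$ by at most $|y'-y|$. Thus (9) gives $\ddot R\ge wE/4+Y$ for $\tau\le\tau_0$.

By Cauchy–Schwarz, $D^2\le E\sum_j(z_j+d_j)\le4\Lambda E$. So the row's contribution to $J$ is
$$\int_0^1\min(\tau,1-\tau)\,\ddot R\,d\tau\ \ge\ \frac{\tau_0^2}2\Big(\frac{w(E+D^2)}{20\Lambda}+Y\Big)\ \ge\ \chi\big(w(E+D^2)+Y\big).\qquad∎$$

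**Theorem 3.** *The flow returned by* solve *is in $P$, costs at most $F$, and satisfies $Ax\le b+\varepsilon\mathbf 1$.*

*Proof.* The first two claims hold because $\mathcal V$ is convex. For the third, note that if $v=$ **prox**$(\xi)$ and $v'\in\mathcal V$, then $f_\xi(v)+f_\xi(v')\ge J(v,v')+2V(\xi)$. Hence
$$f_\xi(v')\ge V(\xi)+J(v,v')-\delta_1.\tag{10}$$

Consider one iteration. Write $v=v_t=(x,y)$, $\tilde\xi=\xi+\eta G(\hat v)$ and $\xi'=\xi+\eta G(v)$. Let $v'$ minimize $f_{\xi'}$ over $\mathcal V$. Apply (10) at $\tilde\xi$, then the guarantee of **prox**, then (10) at $\xi$:
$$\begin{aligned}
V(\xi')&=f_{\tilde\xi}(v')+\eta(G(v)-G(\hat v))\cdot v'\\
&\ge f_{\tilde\xi}(v)+J(v,v')-2\delta_1+\eta(G(v)-G(\hat v))\cdot v'\\
&\ge V(\xi)+\eta G(v)\cdot v-3\delta_1+\Big[J(v,\hat v)+J(v,v')+\eta(G(v)-G(\hat v))\cdot(v'-v)\Big].
\end{aligned}$$

We claim the bracket is non-negative. Use hats for the quantities of the pair $(v,\hat v)$ and primes for those of $(v,v')$. By the definition of $G$,
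$$|(G(v)-G(\hat v))\cdot(v'-v)|\ \le\ \sum_i\big(|\hat y_i-y_i|\,D_i'+|y_i'-y_i|\,\hat D_i\big).$$
For $p\ge0$ and $0\le D\le2\Lambda$,
$$pD\le4\Lambda\Big(\frac{p^2}{y_i+p}+y_iD^2\Big).$$
For $p\le y_i$ this follows from the AM–GM inequality. For $p>y_i$ it follows from $D\le2\Lambda$. Since $y_i\le w_i$, and all three points are tame, Lemma 5 bounds the sum by $(4\Lambda/\chi)(J(v,\hat v)+J(v,v'))$. As $\eta=\chi/(4\Lambda)$, the claim follows.

Let $\xi_T=\eta\sum_tG(v_t)$ be the final vector. Summing over the iterations gives
$$V(\xi_T)\ge V(0)+\eta\sum_tG(v_t)\cdot v_t-3\delta_1T .$$
Fix a row $i$, and let $v^*=(x^*,e_i)$, where $e_i$ is the $i$th unit vector. Since $V(\xi_T)\le f_{\xi_T}(v^*)$,
$$\eta\sum_tG(v_t)\cdot(v_t-v^*)\ \le\ R(v^*)-V(0)+3\delta_1T .$$
Here $R(v^*)\le\lambda+K\ln n+1$ and $V(0)\ge-K/e$, so $R(v^*)-V(0)\le K\lambda$. Also, for any $v=(x,y)$ in $\mathcal V$,
$$G(v)\cdot(v-v^*)=(A_ix-b_i)+y\cdot(b-Ax^*)\ \ge\ A_ix-b_i .$$
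So the average flow violates row $i$ by at most $K\lambda/(\eta T)+3\delta_1/\eta\le\varepsilon$. ∎

## 4 Implementation details and running time

The algorithm calls **prox** $2T=O(\log^{10}(n)/\varepsilon)$ times. It remains to implement each call in time $n^{1+o(1)}$. We first ignore the budget $c\cdot x\le F$.

### 4.1 Eliminating the prices

Write $\xi=(\xi^x,\xi^y)$. For fixed $x$, the prices that minimize $f_\xi$ are
$$y_i(x)=\min\Big(1,\ \tfrac1n\exp\big(-1-(\xi^y_i+\rho_i(x))/K\big)\Big).$$
Let $H(x)=f_\xi(x,y(x))$. By Lemma 5, $H$ is convex. Since the minimizing prices are unique, $H$ is continuously differentiable, and
$$\partial_jH=\xi^x_j+w_ia_jh_j\qquad(j\in B_i).$$
The weight $w_i=y_i(x)+e^{\rho_i-\lambda}$ is a function of $\rho_i$ alone, and its logarithm is 1-Lipschitz in $\rho_i$.

We minimize $H$ by **follow**, with barrier $\Psi_0$ and target value $\min_PH$. The algorithm does not need to know this value. The lengths are
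$$L_j=L^0_j+a_j\sqrt{\frac{w_i}{\mu z_j}}+a_jh_j\Big(\sqrt{\frac{n_iw_i}\mu}+n_i\Big)\qquad(j\in B_i),$$
with $L_j=L_j^0$ for edges in no row. The second term controls the curvature on edge $j$ itself. The third controls its effect on the rest of its block.

**Lemma 6.** *The pair $(H/\mu+\Psi_0,\ L)$ is stable.*

*Proof.* The capacity terms are handled as in Lemma 3. Consider a move of size $\theta$ on $k\in B_i$, and let $d=a_k|x'_k-x_k|$. The three terms of $L_k$ give, respectively,
$$d\le\theta z_k,\qquad d\le\theta\sqrt{\mu z_k/w_i},\qquad h_kd\le\frac\theta{\sqrt{n_iw_i/\mu}+n_i}.$$
By the first bound, $h_k$ changes by at most $2d/z_k$, and both $z_k$ and $h_k$ change by a factor of $1\pm O(\theta)$. So $\rho_i$ changes by $O(h_kd)$. By the third bound, $w_i$ then changes by a factor of $1\pm O(\theta/n_i)$. This proves (3) for the lengths.

The third bound also shows that $w_i/\mu$ changes by at most $O(\theta/n_i)\sqrt{n_iw_i/\mu}$. For each $j\in B_i$, this changes $\partial_jH/\mu$ by $O(\theta/n_i)L_j$. For $j=k$ there is a further change, due to $h_k$, of $O(a_kw_id/(\mu z_k))$. By the second bound this is $O(\theta)L_k$. ∎

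### 4.2 Running time

Once, at the start, apply Theorem 2 to the constraints $|A|x\le\mathbf 1$, with $1/4$ and $1/2$ in place of $\varepsilon$ and $\delta$. By (N3) this gives a flow with $|A|x\le2\cdot\mathbf 1$. Mixing in $x^0$ with inverse-polynomial weight gives a flow with $|A|x\le3\cdot\mathbf 1$ whose capacity slacks are at least $1/\mathrm{poly}$. At this flow $\Psi_0=O(n\log n)$ and $\rho_i\le4\ln(4n)$, so $H\le\mathrm{poly}$. Every run of **follow** starts there.

The next lemma plays the role of Lemma 4. The important difference is that $\kappa$ no longer depends on $\varepsilon$.

**Lemma 7.** *With $\kappa=\chi/(6\Lambda^2)$,* follow *minimizes $H$ over $P$ to any inverse-polynomial accuracy in time $n^{1+o(1)}$.*

*Proof.* Let $x^\circ$ minimize $H$ over $P$. The quantity $H+\mu\Psi_0$ never increases during the run. So $H\le\mathrm{poly}$ at every iterate, and all iterates, as well as $x^\circ$, are tame.

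We show that every phase is good. Let $x$ be $\kappa$-stationary, and let $\Delta=x^\circ-x$. Put $v=(x,y(x))$, $v'=(x^\circ,y(x^\circ))$ and $J=J(v,v')$. Convexity of $H$ gives
$$H(x)+\tfrac12\nabla H(x)\cdot\Delta\ \le\ H\big(\tfrac{x+x^\circ}2\big)\ \le\ f_\xi\big(\tfrac{v+v'}2\big)=\tfrac12\big(H(x)+H(x^\circ)-J\big),$$
that is,
$$\nabla H(x)\cdot\Delta\le-(H(x)-H(x^\circ))-J.\tag{11}$$

Let $s^\circ$ denote the capacity slacks of $x^\circ$, and let $Q=\sum_s\sigma(s)(1+s^\circ/s)$. Note that $Q$ is at least the number of edges. We bound the contributions of the three terms of $L$ to $\|L\Delta\|$.

The first contributes at most $Q$, by (2).

For the second, the AM–GM inequality gives
$$d_j\sqrt{\frac{w_i}{\mu z_j}}\ \le\ \frac{w_i}\mu\cdot\frac{d_j^2}{z_j+d_j}+1+\frac{d_j}{z_j}.$$
Also $d_j/z_j\le|\Delta_j|/x_j\le1+x_j^\circ/x_j$. So this term contributes at most $\sum_iw_iE_i/\mu+2Q$.

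For the third, use $h_j\le\Lambda$, $D_i\le2\Lambda$, and $D_i\sqrt{n_iw_i/\mu}\le w_iD_i^2/\mu+n_i$. It contributes at most $\Lambda\sum_iw_iD_i^2/\mu+3\Lambda^2Q$.

Adding these bounds and applying Lemma 5,
$$\kappa\|L\Delta\|\ \le\ \kappa\Big(\frac{\Lambda J}{\chi\mu}+6\Lambda^2Q\Big)\ \le\ \frac J\mu+Q .$$
Now stationarity, (11) and (2) give
$$0\ \le\ -\frac{H(x)-H(x^\circ)+J}\mu+\sum_s\sigma(s)\Big(1-\frac{s^\circ}s\Big)+\frac J\mu+Q\ =\ -\frac{H(x)-H(x^\circ)}\mu+2\alpha\Psi_0(x).$$
So the phase is good.

Lemmas 2 and 6 now give the accuracy, a bound of $n^{1+o(1)}$ steps, and $\Psi_0=O(n\log n)$. The last bound keeps the capacity slacks above $\exp(-O(\log^2n))$, and tameness gives $w_i\le\mathrm{poly}$. So the range condition holds, and Lemma 1 gives the running time. ∎

We can now prove the main result.

**Theorem 4.** *Let $P$ be a flow polytope. In time $n^{1+o(1)}/\varepsilon$, a deterministic algorithm either correctly reports that (1) is infeasible, or returns $x\in P$ with*
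$$Mx\le(1+\varepsilon)b,\qquad M'x\ge(1-\varepsilon)b',\qquad c\cdot x\le\mathrm{opt}+\delta .$$

*Proof.* Suppose $F\ge\mathrm{opt}+\delta$. Lemma 7 applies equally to $H+\nu\,c\cdot x$ for $0\le\nu\le\mathrm{poly}$, since this changes only $\xi^x$. So Lemma 9 in the appendix implements **prox**, including the budget, in time $n^{1+o(1)}$. Thus **solve** takes time $n^{1+o(1)}/\varepsilon$. By Theorem 3 and (N3), it returns a flow of cost at most $F$ that meets the side constraints as required.

For an arbitrary guess $F$, declare failure if the run exceeds its bounds on time or number size, or if it does not produce such a flow. Failure implies $F<\mathrm{opt}+\delta$. Hence failure at $F=1+\sum_j|c_j|u_j$ proves infeasibility. Otherwise, $O(\log n)$ rounds of bisection find a successful guess $F\le\mathrm{opt}+2\delta$. Halving $\delta$ finishes the proof. ∎

## 5 Applications

*Column generation.* Let each edge of an acyclic graph carry a cost and sparse non-negative packing and covering columns. Consider the linear program with one variable per source–sink path, whose cost and columns are the sums of those of its edges. Assume a polynomial bound on the sum of the variables. This is the Dantzig–Wolfe setting in which pricing is a shortest-path dynamic program.

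Add an edge from the sink to the source, with that bound as its capacity. The non-negative circulations are then exactly the weighted sums of paths. So Theorem 4 solves the whole program in time $n^{1+o(1)}/\varepsilon$, whereas a single pricing call takes time $\Theta(n)$. The solution is returned as an edge flow, from which a random walk samples a path in proportion to its weight.

*Multicommodity flow with side constraints.* Give each commodity its own network, and take the disjoint union. Shared capacities, commodity-dependent consumption rates, budgets on arbitrary edge sets, and minimum service levels are all packing or covering rows. Theorem 4 handles any mixture of them in time almost linear in the size of this formulation, times $1/\varepsilon$. For ordinary $k$-commodity flow the size is $\Theta(mk)$, so in that case we match, but do not improve, the bound of [6].

*Fractional network design.* We are given a directed graph with $m$ edges, positive edge costs, and $k$ terminal pairs with positive requirements. The task is to buy capacities $y$ of minimum cost so that each pair, by itself, can route its requirement. This includes the flow relaxations of directed Steiner tree and Steiner forest, and the bidirected cut relaxation.

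Use one copy of the graph for each flow $f^i$ and one isolated cycle for each $y_e$, with all capacities equal to the largest requirement. The side constraints are $f^i_e-y_e\le0$. For $\varepsilon\le1/3$, Theorem 2 returns exact flows with $f^i_e\le(1+3\varepsilon)y_e+2\delta$. These larger capacities are feasible. Since $\mathrm{opt}\ge1$, they cost at most $(1+4\varepsilon)\mathrm{opt}$ when $\delta$ is small enough. The time is $(mk)^{1+o(1)}/\varepsilon^2$.

## 6 Future directions

Can Theorem 2 be improved to time $n^{1+o(1)}/\varepsilon$? Sections 3 and 4 do not use the signs of $A$, but they need an upper bound on each $|A_i|x^*$ in advance. The slow algorithm discovers these scales as it runs.

In [15] the factor $1/\varepsilon^2$ multiplies only the number of rows and columns, not the number of non-zeros. Can sampling achieve the same for dense side constraints on a network?

The proofs use the network only through Theorem 1 and the constructions that give the normal form and the starting point. The minimum-ratio-cut data structure of [9] suggests an analogue for systems of difference constraints, and [7] suggests a version that handles edge insertions. We have not worked out either.

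Finally, the $n^{o(1)}$ factor inherited from Theorem 1 is large, and we make no claim of practicality. Simpler cycle data structures [10] may help.

## Appendix: Utility lemmas

The first lemma justifies the normal form.

**Lemma 8.** *In time $n^{1+o(1)}$ one can either detect infeasibility or reduce to an instance of size $O(n)$ that satisfies (N1) and (N2), and also (N3) in the case of problem (1).*

*Proof.* Replace each edge that has $k$ non-zero side coefficients by a path of $k+1$ edges of the same capacity. The first edge carries the cost, and each of the others carries one coefficient. This gives (N1).

For problem (1), divide each row by its right-hand side and negate the covering rows. Next to each edge that carries a covering coefficient, add a parallel edge with the same capacity, no cost and no coefficient. A feasible flow of the original instance can send its surplus over these bypasses, so that every covering row is exactly tight. Then $|A|x^*\le\mathbf 1$. Conversely, any flow in the new network gives a flow in the old one with the same cost, the same packing loads, and at least the same coverage. This gives (N3).

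For (N2), delete edges of capacity zero. Use [3] to find an integral flow in $P$, or to determine that $P$ is empty. Compute the strongly connected components of its residual graph. An edge between different components lies on no residual cycle, so its flow is the same throughout $P$. Substitute these values and delete those edges. Check and discard any rows that become empty. This preserves (N1) and (N3), and it can only reduce the tolerance $\varepsilon|A|x$.

In each component choose a root, an out-tree and an in-tree. For each residual arc, take the closed walk from the root through that arc and back, along the trees. The sum of these walks can be computed in linear time. It uses each residual arc at least once and at most $4m+1$ times, where $m$ is the number of edges. Add $1/(10m)$ times this sum to the integral flow. Every capacity slack is then at least $1/(10m)$. ∎

The second lemma is the standard Lagrangian treatment of one linear constraint.

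**Lemma 9.** *Let $H$ be convex with $H\ge-\mathrm{poly}$ on $P$, and let $|F|\le\mathrm{poly}$. Suppose some $x^*\in P$ has $H(x^*)\le\mathrm{poly}$ and $c\cdot x^*\le F-\delta$. Then $H$ can be minimized over $\{x\in P:c\cdot x\le F\}$ within any $\delta_1\ge1/\mathrm{poly}$, using $O(\log n)$ minimizations over $P$, within $\delta_1/2$, of functions $H_\nu=H+\nu(c\cdot x-F)$ with $0\le\nu\le\mathrm{poly}$.*

*Proof.* Let $H^*$ be the constrained minimum, and let $x_\nu$ be the computed minimizer of $H_\nu$. Then $H_\nu(x_\nu)\le H^*+\delta_1/2$. If $c\cdot x_0\le F$, return $x_0$.

For a large enough $\nu=\mathrm{poly}$,
$$H_\nu(x_\nu)\le H(x^*)-\nu\delta+\delta_1/2<\min_PH,$$
so $c\cdot x_\nu<F$. Bisection therefore finds $\nu<\nu'$, within any inverse-polynomial distance, with $c\cdot x_\nu>F\ge c\cdot x_{\nu'}$. Return the convex combination $x$ of these two flows that has cost $F$. By convexity,
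$$H(x)=H_\nu(x)\le H^*+\delta_1/2+(\nu'-\nu)\,|c\cdot x_{\nu'}-F|\le H^*+\delta_1.\qquad∎$$
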